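\documentclass[a4paper,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2.5cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
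\numberwithin{equation}{section}

\title[Two shocks and a supersonic vortex sheet]{Ill-posedness of the generalized Riemann problem for two shocks and a supersonic vortex sheet}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the two-dimensional isentropic Euler equations can be ill-posed near a planar Riemann solution all of whose waves are stable. This solution consists of two uniformly stable shocks and a supersonic vortex sheet. Suppose that both compression ratios exceed an absolute constant. Then, for every convex analytic pressure law and every supersonic sheet, there are piecewise smooth solutions with the same three fronts whose data tend to the Riemann data in $C^\infty$, while every H\"older norm of the density between the shocks tends to infinity at times tending to zero. The same happens for arbitrarily weak shocks and suitable velocity jumps. The cause is a loop of Doppler shifted reflections, which returns a sound wave to a kink mode of the sheet as many times as desired. The linearized problem is studied through a functional equation, and exact solutions are obtained as convergent series of entire functions.
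\end{abstract}

\maketitle
\tableofcontents

This article deals with the Cauchy problem of gas dynamics for data which are smooth on both sides of a curve and jump across it. In one space dimension, such a jump is resolved for a short time by a small distortion of the solution to the Riemann problem \cite{LiYu}. Whether this remains true in several dimensions is a question going back to Majda \cite{Majda83,Majda84}, and the natural requirement is that each wave of the Riemann solution be stable on its own. We prove that, for the isentropic Euler equations in dimension two, this requirement is not sufficient for well-posedness, on a whole open set of Riemann data.

Single waves are well understood. Shock fronts were constructed by Majda \cite{Majda83}, rarefaction waves by Alinhac \cite{Alinhac}, and supersonic vortex sheets by Coulombel and Secchi \cite{CS04,CS08}. As for combinations, two shocks are treated in \cite{Metivier}, a shock and a rarefaction in \cite{Li}, and analytic data in \cite{Harabetian}. Chen and Li \cite{ChenLi} showed that the compatibility conditions hold automatically when three waves are present, and addressed patterns containing a vortex sheet by a Nash--Moser iteration. More recently, structural stability was proved for two rarefactions by Luo and Yu \cite{LuoYu}, and for the patterns shock--rarefaction and rarefaction--sheet--rarefaction by Jia and Luo \cite{JiaLuo}. The negative results known to us are of other kinds. They concern subsonic sheets, which are already unstable alone \cite{XieZhao}, breakdown at large times \cite{LXZ}, or nonuniqueness of merely bounded solutions obtained by convex integration \cite{CDK,KM}.

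We consider the pattern shock--sheet--shock, with a supersonic sheet. For strong shocks, no number of derivatives of the data controls any H\"older norm of the solution, on any time interval (Theorem \ref{th strong}). Weak shocks do not prevent the phenomenon (Theorem \ref{th weak}). Our solutions are exact, they have three smooth fronts, and these fronts satisfy the stability conditions of \cite{Majda83} and \cite{CS08} at every point. The linearized problem has an infinite loss of derivatives too. Hence, for this pattern, the stability of the individual waves cannot provide the estimates required by a Nash--Moser scheme such as that of \cite{ChenLi}.

The mechanism is the following. A sound wave with tangential wave number $\eta$ and phase velocity $\sigma$ along the sheet is reflected with a finite coefficient, except for three values of $\sigma$ \cite{Miles}. These are the velocities of the kink modes \cite{ArtolaMajda}, for which a wave of duration $t$ is amplified by a factor $\eta t$; see \cite{CG} for the general theory. Reflection on a receding shock preserves $\eta$ and shifts $\sigma$, and the two shocks shift it in opposite directions. A suitable sequence of reflections therefore brings the wave back to the kink velocity. Each such loop multiplies the time by a fixed factor, so any number of loops fit into an arbitrarily short interval. That repeated amplification can destroy well-posedness was shown by Benoit \cite{Benoit} for a linear corner problem. In \cite{Williams} and \cite{Kilque} the return to a critical frequency is produced by resonances with an oscillating background, for linear problems and for model profile equations respectively.

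The proof has three parts. (i) A functional equation for the Laplace transform shows that a loop creates growth faster than any power. Equations of this type, written with hyperbolic angles, come from the work of Fraley \cite{Fraley} and Wouchuk \cite{Wouchuk} on the Richtmyer--Meshkov problem. (ii) We pass to the nonlinear problem by an expansion in powers of the amplitude, as in Grenier's method \cite{Grenier}. We do not know the exact growth rate, and a pigeonhole argument replaces it. The series converges in a graded algebra of entire functions, so only constant coefficient estimates are needed between the shocks. (iii) We show that, for strong shocks, a dense set of Riemann data carries exactly one loop, which excludes cancellations.

Section \ref{s1} contains the assumptions and the statements. The fronts are straightened in Section \ref{s2}, and upper bounds for the linearized system are obtained in Section \ref{s3}. Sections \ref{s4}, \ref{s5} and \ref{s6} carry out parts (i), (ii) and (iii).

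The letters $C$ and $c$ stand for positive constants which may change from line to line. Unless an index says otherwise, they depend only on the pressure law and on the planar solution.

\section{Notation and assumptions}\label{s1}

\subsection{Position of the problem}

Let $\mathbb{T}=\R/2\pi\mathbb{Z}$. For $U=(\rho,\bu)$ and $(x,y)\in\R\times\mathbb{T}$, we study the system
\begin{equation}\label{euler}
\partial_t\rho+\operatorname{div}(\rho\bu)=0,\qquad \partial_t(\rho\bu)+\operatorname{div}(\rho\bu\otimes\bu)+\nabla p(\rho)=0 .
\end{equation}

\begin{assumption}[convex pressure law]\label{a1}
The function $p$ is real analytic on $(0,\infty)$, with $p'>0$ and $p''\geq0$.
\end{assumption}

This includes $p=\rho^\gamma$ for all $\gamma\geq1$. The two sides of the sheet are indexed by $\iota\in\{+,-\}$. After a change of frame and of units, we have $p'(1)=1$, and a planar solution made of two shocks and a vortex sheet reads
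\[
\bar U=\begin{cases}(1,\,0,\,\iota V)&\text{if } 0<\iota x<M_\iota t,\\
\big(1/R_\iota,\,-\iota M_\iota(R_\iota-1),\,\iota V\big)&\text{if } \iota x>M_\iota t.\end{cases}
\]
Here $V>0$, the numbers $R_\iota>1$ are the compression ratios, and $M^2=(p(1)-p(1/R))/(R-1)$ on each side. Since $RM^2$ is the slope of a chord of $p$,
\begin{equation}\label{chord}
p'(1/R)\leq RM^2\leq1 ,
\end{equation}
and $R\mapsto M$ is a decreasing homeomorphism from $(1,\infty)$ onto $(0,1)$. By \eqref{chord}, both shocks satisfy the Lax inequalities and Majda's uniform stability condition $M^2(R-1)<1$. The stability condition of \cite{CS04,CS08} for the sheet is the following one.

\begin{assumption}[supersonic sheet]\label{a2}
We have $V>\sqrt2$.
\end{assumption}

Assumptions \ref{a1} and \ref{a2} are in force throughout. A \emph{piecewise smooth solution} on $[0,t_0]$ is a weak solution of \eqref{euler} with two Lax shocks $x=\chi_\pm(t,y)$ and a vortex sheet $x=\chi_0(t,y)$. The fronts are $C^\infty$, vanish at $t=0$ and satisfy $\chi_-<\chi_0<\chi_+$ for $t>0$, and $U$ is $C^\infty$ up to the boundary in each of the four regions they delimit.

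\begin{definition}\label{def unstable}
The solution $\bar U$ is \emph{unstable} if there are piecewise smooth solutions $U^n$ on intervals $[0,t_n]$, with $t_n\to0$, such that:
\begin{enumerate}[label=\roman*)]
\item $U^n(0)-\bar U(0)$ is supported in $|x|\leq1$, and tends to zero in $C^k(\{\pm x\geq0\})$ for every $k$;
\item in each of the four regions, $U^n$ tends uniformly to the corresponding state of $\bar U$, and the gradients of the fronts tend uniformly to those of the planar fronts;
\item on $\mathcal{D}_n=\{\chi^n_-(t_n,y)<x<\chi^n_+(t_n,y)\}$, we have
\[
\|\rho^n(t_n)\|_{C^{0,s}(\mathcal{D}_n)}\to\infty\ \text{ for every } s\in(0,1],\qquad \|\nabla\rho^n(t_n)\|_{L^2(\mathcal{D}_n)}\to\infty .
\]
\end{enumerate}
\end{definition}

\begin{theorem}\label{th strong}
There is an absolute constant $R_0$ such that $\bar U$ is unstable whenever $R_+>R_0$ and $R_->R_0$.
\end{theorem}

\begin{theorem}\label{th weak}
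Let $M_\pm\in(0,1)$ satisfy $\frac{1-M_+}{1+M_+}+\frac{1-M_-}{1+M_-}<1$. Then the set of $V>\sqrt2$ for which $\bar U$ is unstable is unbounded.
\end{theorem}

The condition of Theorem \ref{th weak} holds when $M_\pm>1/3$, hence for all sufficiently weak shocks.

\begin{remark}
Instability excludes well-posedness in the sense of Hadamard: near $\bar U$, either uniqueness or continuous dependence fails, whatever loss of regularity is allowed. We do not claim nonexistence for an individual smooth datum, and we make no attempt to optimize $R_0$.
\end{remark}

\subsection{Lopatinskii determinant of the sheet}

Let $\HH=\{\Im\sigma>0\}$ and $V_\iota=\iota V$. The function $\cosh$ maps the half-strip $\Pi=\{\Re\theta>0,\ 0<\Im\theta<\pi\}$ conformally onto $\HH$, and is a homeomorphism between the closures. For $\sigma\in\overline\HH$ we define $\theta_\iota\in\overline\Pi$ and
\[
\nu_\iota=\sigma-V_\iota=\cosh\theta_\iota,\qquad \xi_\iota=\sinh\theta_\iota .
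\]
The difference $\xi_\iota-\nu_\iota=-e^{-\theta_\iota}$ has nonnegative imaginary part and is $O\big((1+|\sigma|)^{-1}\big)$. The Lopatinskii determinant of the sheet is
\[
\Delta=\nu_+^2\xi_-+\nu_-^2\xi_+=(\xi_++\xi_-)(\xi_+\xi_-+1).
\]
It is equivalent to $2\sigma^3$ at infinity, and
\[
\Delta\,(\xi_+-\xi_-)(\xi_+\xi_--1)=-4V\sigma\big((\sigma^2-V^2)^2-2(\sigma^2+V^2)\big).
\]
By Assumption \ref{a2} the five roots of this polynomial are real. Thus
\begin{equation}\label{Delta}
1/\Delta=O\big((\Im\sigma)^{-5}\big)\quad\text{on bounded subsets of }\HH .
\end{equation}

Let $\cJ=(1-V,V-1)$ and $\Theta=\operatorname{arcosh}(2V-1)$. On $\overline\cJ$ we define $\vartheta_\pm\in[0,\Theta]$ by $\cosh\vartheta_\pm=V\mp\sigma$. Then $\theta_+=\vartheta_++i\pi$ and $\theta_-=\vartheta_-$, so that
\begin{equation}\label{signs}
\xi_+=-\sinh\vartheta_+<0<\sinh\vartheta_-=\xi_-\quad\text{on }\cJ .
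\end{equation}
All these functions extend holomorphically across $\cJ$. The zeros of $\Delta$ in $\cJ$ are the kink velocities $0$ and $\pm\sigma^\flat$, where $\sigma^\flat=(V^2+1-\sqrt{4V^2+1})^{1/2}$ is characterized in $(0,V-1)$ by $\sinh\vartheta_+\sinh\vartheta_-=1$.

\subsection{Doppler shifts and loops}

Write $M_\iota=\tanh\beta_\iota$, and define
\[
G_\iota(\sigma)=V_\iota+\cosh(\theta_\iota+2\beta_\iota).
\]
As will be seen in Section \ref{s4}, a wave which comes back from the shock $\iota$ with velocity $\sigma$ had left the sheet with velocity $G_\iota(\sigma)$. The maps $G_\iota$ are continuous on $\overline\HH$, satisfy $\Im G_\iota(\sigma)\geq e^{2\beta_\iota}\Im\sigma$, and have derivative $\sinh(\vartheta_\iota+2\beta_\iota)/\sinh\vartheta_\iota>1$ on $\cJ$.

For a word $\bb=(\iota_0,\dots,\iota_{k-1})$ of length $|\bb|=k$, the \emph{orbit} of $\sigma$ is defined by $\sigma_0=\sigma$ and $\sigma_{i+1}=G_{\iota_i}(\sigma_i)$, and we set $G_\bb(\sigma)=\sigma_k$. Powers of words refer to concatenation. The next assumption is made only where it is mentioned.

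\begin{assumption}[single loop]\label{a3}
There are a zero $\sigma_*\in\cJ$ of $\Delta$ and a nonempty word $\ba$ such that:
\begin{enumerate}[label=\roman*)]
\item $G_\ba(\sigma_*)=\sigma_*$, and the corresponding orbit lies in $\cJ$;
\item every word $\bb$ such that $G_\bb(\sigma_*)=\sigma_*$ is a power of $\ba$.
\end{enumerate}
\end{assumption}

\begin{theorem}\label{th loop}
If $(V,M_+,M_-)$ is a limit of parameters satisfying Assumption \ref{a3}, then $\bar U$ is unstable.
\end{theorem}

\section{Derivation of the system}\label{s2}

\subsection{Straightening the fronts}

The reflection $x\mapsto-x$ turns the left side into a right side with tangential velocity $V_-$. All functions below are pairs indexed by $\iota$, and the index is dropped when both sides are treated alike. Between the sheet and the shock we set
\[
x=X+\Phi(t,X,y),\qquad 0\leq X\leq Mt,\qquad \Phi(0,0,y)=0,
\]
and, as in \cite{CS08}, we require the surfaces $X=\mathrm{const}$ to be carried by the flow. Let $V_\iota+v$ be the tangential velocity, $h=\int_1^\rho p'(r)\,dr/r$ the enthalpy, and $\DD=\partial_t+(V_\iota+v)\partial_y$. Then $\DD$ is the material derivative, the normal velocity is $\DD\Phi$, and \eqref{euler} becomes
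\begin{equation}\label{nl int}
\frac{\DD h}{p'(\rho)}+\frac{\DD\Phi_X}{1+\Phi_X}+v_y=0,\qquad \DD^2\Phi+\frac{h_X}{1+\Phi_X}=0,\qquad \DD v+h_y+\Phi_y\,\DD^2\Phi=0 .
\end{equation}
With $w=(h,v,\Phi_t,\Phi_X,\Phi_y)$, the nonlinear terms have the form $Q(w)\cdot(\partial_tw,\partial_yw)$, where $Q$ is analytic and $Q(0)=0$. The conditions on the sheet are linear:
\begin{equation}\label{sheet}
h_+=h_-,\qquad\Phi_++\Phi_-=0\qquad\text{on }X=0 .
\end{equation}

The shock is $x=\chi=Mt+\Phi(t,Mt,y)$. The trace of $w$ is a system of analytic coordinates for the inner state together with $\nabla\chi$. Since $M$ is not a characteristic speed of the constant outer state $\bar U^o$, the Rankine--Hugoniot conditions can be solved for the outer trace, in the form $U^o=\bar U^o+\mathcal{H}(w)$ with $\mathcal{H}$ analytic. Since $M$ is not a characteristic speed of the inner state either, $\mathcal{H}'(0)$ has rank three. Set $\mathfrak{j}(\rho)^2=(p(\rho)-p(1/R))(R-1/\rho)$, and let $\mathbf{n}$ be the unit normal to the shock pointing to the outer state. The manifold $\mathcal{H}=0$ is described by the usual relations
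\[
\bu=\bar\bu^o+\mathfrak{j}(\rho)\,\mathbf{n},\qquad \frac{\chi_t}{(1+\chi_y^2)^{1/2}}-\bar\bu^o\cdot\mathbf{n}=\frac{\rho\,\mathfrak{j}(\rho)}{\rho-1/R}.
\]
With $u=\Phi_t+V_\iota\Phi_y$, their linearization is $\cB w=0$, where
\begin{gather*}
\cB w=\big(u-bh,\ \ v+a\Phi_y,\ \ a(u+M\Phi_X)-dh\big),\\
a=M(R-1),\qquad b=\frac{1+M^2}{2M}=\coth2\beta,\qquad d=\frac{R(1-M^2)}2 .
\end{gather*}
Hence $\mathcal{H}'(0)=\mathcal{C}\cB$ for an invertible matrix $\mathcal{C}$, and the Rankine--Hugoniot conditions read
\begin{equation}\label{nl shock}
\cB w=\mathcal{C}^{-1}(U^o-\bar U^o)+Q^b(w)\qquad\text{on }X=Mt,
\end{equation}
with $Q^b$ analytic and $Q^b(w)=O(|w|^2)$. We shall prescribe the trace $U^o$ first, and recover the initial data from it afterwards.

\subsection{The linearized system}

For a mode $e^{i\eta y}$, set $D=\partial_t+i\eta V_\iota$, $u=D\Phi$ and $w=(h,v,\Phi_t,\Phi_X,i\eta\Phi)$. The \emph{full problem} is
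\begin{equation}\label{lin}
Dh+u_X+i\eta v=F_1,\qquad Du+h_X=F_2,\qquad Dv+i\eta h=F_3
\end{equation}
in the two wedges $0\leq X\leq Mt$, with \eqref{sheet}, $\cB w=g$ on $X=Mt$, and $\Phi(0,0)=0$. We also use two auxiliary problems, both with zero initial data.
\begin{itemize}[leftmargin=20pt]
\item The \emph{sheet problem} is \eqref{lin}, \eqref{sheet} on $\{X\geq0,\ t\geq0\}$, with $F$ extended by zero outside the wedges.
\item The \emph{shock problem} is \eqref{lin} with $F=0$, on one side, on $\{X\leq Mt,\ t\geq0\}$, with $\cB w=g$. Here $g$ vanishes near $t=0$.
\end{itemize}
Solutions are such that $w$ is continuous. We write $|f(t)|$ for the supremum over $X$ and $\iota$, and $|f|_t=\sup_{s\leq t}|f(s)|$. A function on the wedges is called \emph{entire} if, on each of them, it is the restriction of an entire function on $\CC^2$. We recall Bernstein's bound: a homogeneous polynomial $f$ of degree $k$ satisfies
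\begin{equation}\label{bernstein}
|f(t,X)|\leq C^k(|t|+|X|)^k\max_{0\leq z\leq M}|f(1,z)|\qquad\text{on }\CC^2 .
\end{equation}

\begin{lemma}\label{crude}
For $\eta\in\CC$ and continuous data, each of the three problems has a unique solution on any time interval. There is a constant $\Omega\geq5V+1$ such that the following holds.
\begin{enumerate}[label=\roman*)]
\item Let $\omega=t^Pe^{\Gamma t}$, with $P\geq1$ and $\Gamma\geq\Omega|\eta|$. If $|g|\leq\omega$ and $|F|\leq\omega'$ on $[0,t_0]$, then $|w|\leq C\omega$ on $[0,t_0]$.
\item For entire data, the solution of the full problem is entire, and that of the sheet problem is entire in $t$ along each ray $X=zt$.
\item For $\zeta>0$, the function $w(\zeta t,\zeta X)$ is the solution associated with $\zeta\eta$, $\zeta F(\zeta\cdot)$ and $g(\zeta\cdot)$. In case ii), this holds for all $\zeta\in\CC^*$.
\end{enumerate}
\end{lemma}

\begin{proof}
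Suppose first that $\eta=0$. Then $u\pm h$ are transported at speeds $\pm1$, and $v$, $h+\Phi_X$ at speed $0$, with sources given by $F$. On the sheet, $(u+h)_\iota=-(u-h)_{-\iota}$. On the shock, $u-h=e^{-4\beta}(u+h)+2g_1/(1+b)$, and the other two conditions give $v$ and $\Phi_X$. Since $e^{-4\beta}<1$, integration along the reflected characteristics yields a unique solution $w^{(0)}$, with
\[
|w^{(0)}|_t\leq C\Big(|g|_t+\int_0^t|F(s)|\,ds\Big).
\]
The function $\Phi$ is recovered from its gradient by integration along rays. If $F$ and $g$ are homogeneous of degrees $k-1$ and $k$, then $w^{(0)}$ is homogeneous of degree $k$. For the full problem with polynomial data, it is a polynomial. Indeed, \eqref{lin} has a polynomial solution, and we may add multiples of $(t-X)^k$, $(t+X)^k$, $X^k$, $X^k$ to the four transported quantities. The boundary conditions then form a square linear system, which is injective by uniqueness.

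For general $\eta$, we move the terms containing $\eta$ to the right-hand sides. The problem becomes $w=w^{(0)}+\eta\mathcal{V}w$, where $\mathcal{V}$ is independent of $\eta$, satisfies $|\mathcal{V}w|_t\leq C\int_0^t|w|_s\,ds$, and raises the degree of homogeneity by one. For the full problem it preserves polynomials. Thus $w=\sum_m\eta^m\mathcal{V}^mw^{(0)}$. Point i) follows from $\int_0^t\omega\leq\omega/\Gamma$. Points ii) and iii) follow by expanding the data into homogeneous parts, using $|\mathcal{V}^mf|_1\leq C^m|f|_1/m!$ and \eqref{bernstein}. For $\zeta>0$, point iii) is a change of variables.
\end{proof}

\subsection{Incoming and outgoing waves}

In this paragraph $\eta=1$. For $\theta\in\CC$, let
\[
e_\theta=e^{i(V_\iota+\cosh\theta)t-iX\sinh\theta},\qquad E_\theta=h\cosh\theta+u\sinh\theta+v,\qquad E'_\theta=u\cosh\theta+h\sinh\theta .
\]
System \eqref{lin} implies
\begin{equation}\label{green}
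\partial_t(e_\theta E_\theta)+\partial_X(e_\theta E'_\theta)=e_\theta\,(F_1\cosh\theta+F_2\sinh\theta+F_3).
\end{equation}
The Laplace transform is $\hat f(\sigma)=\int_0^\infty e^{i\sigma t}f(t)\,dt$. Along a line $X=\mathrm{const}$, we define the outgoing and incoming amplitudes
\[
\cO_\iota=\nu_\iota\hat u_\iota+\xi_\iota\hat h_\iota,\qquad \cI_\iota=\nu_\iota\hat u_\iota-\xi_\iota\hat h_\iota .
\]
On the sheet, $\hat u_\iota=-i\nu_\iota\hat\Phi_\iota$, so \eqref{sheet} gives
\begin{equation}\label{scatter}
\hat h=-\frac{\nu_-^2\cI_++\nu_+^2\cI_-}{\Delta},\qquad \cO=S\,\cI,\qquad
S=\frac1\Delta\begin{pmatrix}\nu_+^2\xi_--\nu_-^2\xi_+&-2\nu_+^2\xi_+\\-2\nu_-^2\xi_-&\nu_-^2\xi_+-\nu_+^2\xi_-\end{pmatrix}.
\end{equation}
By \eqref{signs}, no entry of $\Delta S$ vanishes on $\cJ$.

Along a line $X=Mt+X'$, we take transforms at the frequency $V_\iota+\mu$, where $\mu=\cosh\alpha/\cosh\beta$ and $\alpha\in\Pi$. This is the frequency of $e_\theta$ on that line for both values $\theta=\beta\pm\alpha$. The corresponding transforms of $E'_\theta-ME_\theta$ are
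\[
L^\pm=\mu\,\hat u\pm\frac{\sinh\alpha}{\cosh\beta}\,\hat h-M\hat v .
\]
On the shock, the third boundary condition reads $a(\frac{d}{dt}+iV_\iota)\Phi=dh+g_3$. Therefore $\hat u=b\hat h+\hat g_1$ and $\hat v=\hat g_2+(d\hat h+\hat g_3)/\mu$. Using $\cosh\alpha\cosh(\alpha\pm2\beta)=\sinh^2(\alpha\pm\beta)+\cosh^2\beta$, we find
\begin{equation}\label{Lpm}
L^\pm=Z^\pm\hat h+\mu\hat g_1-M\hat g_2-\frac M\mu\hat g_3,\qquad Z^\pm=\frac{\sinh^2(\alpha\pm\beta)+\kappa}{\cosh\alpha\,\cosh\beta\,\sinh2\beta},
\end{equation}
where $\kappa=(1-RM^2)\cosh^2\beta$. By \eqref{chord}, $0\leq\kappa<\cosh^2\beta$. It follows that
\begin{equation}\label{uniform}
\sinh^2(\alpha+\beta)+\kappa\neq0\qquad\text{for }\alpha\in\overline\Pi .
\end{equation}
Indeed, if $\sinh(\alpha+\beta)$ is purely imaginary, then $\Im\alpha=\pi/2$ and its modulus is at least $\cosh\beta$.

\section{Estimates for the linearized system}\label{s3}

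From now on $T$ is a large parameter, and $\eta$ is real.

\subsection{Polynomial bounds}

We first observe that the enthalpy controls the other unknowns.

\begin{lemma}\label{recover}
Let $w$ solve the full problem or the shock problem, with $F=0$ and $|\eta|\leq1$. Let $\omega\geq0$ be such that $\omega e^{-t/2T}$ is nondecreasing. If $|h|+|g|\leq\omega$ on $[0,t_0]$, then $|w|\leq T^C\omega$ on $[0,t_0]$.
\end{lemma}

\begin{proof}
Since $\int_0^t\omega\leq2T\omega$, an integration in time costs a factor $CT$. On the shock, the third boundary condition bounds $\Phi$ by one integration, and the three conditions then bound $u$, $v$ and $\Phi_X$. Starting from the shock or from $t=0$, we integrate successively
\[
Dv=-i\eta h,\qquad(D-\partial_X)(u-h)=i\eta v,\qquad D\Phi=u,\qquad D(h+\Phi_X)=-i\eta v.\qedhere
\]
\end{proof}

Each front taken alone creates at most polynomial growth.

\begin{lemma}\label{single}
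Let $|\eta|\leq1$. The solutions of the sheet problem and of the shock problem satisfy respectively
\[
|w(t)|\leq T^C\int_0^te^{(t-s)/2T}|F(s)|\,ds,\qquad |w(t)|\leq T^C\sup_{s\leq t}e^{(t-s)/2T}|g(s)| .
\]
In the second case, if $g=0$ for $t\leq t_1$, then $w$ and $\Phi$ vanish for $t+X\leq(1+M)t_1$.
\end{lemma}

\begin{proof}
The last assertion and the case $\eta=0$ come from the proof of Lemma \ref{crude}. By dilation and conjugation, we may then assume $\eta=1$. By causality, we may assume that the data vanish for large $t$. All Laplace transforms then exist, and are bounded in $X$, for $\Im\sigma$ large.

\emph{Step 1: multipliers.} We use the norm $\sup_te^{-t/2T}|f(t)|$. Call a holomorphic function $m$ on $\HH$ \emph{tame} if $m=m_\infty+O(1/|\sigma|)$ at infinity and $m=O((\Im\sigma)^{-C})$ on bounded sets. Then $m-m_\infty$ has norm at most $T^C$ in the Hardy space $H^2$ of $\{\Im\sigma>1/4T\}$. By the Paley--Wiener theorem and the Cauchy--Schwarz inequality, $m$ acts as a causal convolution of norm at most $T^C$.

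For $X\geq0$, write $e^{i\xi X}=e^{i\nu X}e^{i(\xi-\nu)X}$. The first factor is a delay by $X$. The second differs from $1$ by at most $CX/(1+|\sigma|)$. So $e^{i\xi X}$ has norm at most $T^C(1+X)e^{-X/2T}$, and both the supremum and the integral of this bound over $X$ are at most $T^C$.

\emph{Step 2: the sheet.} Identity \eqref{green} with $\theta=\pm\theta_\iota$ gives
\[
(\partial_X-i\xi)\cO=\nu\hat F_1+\xi\hat F_2+\hat F_3=:f^+,\qquad(\partial_X+i\xi)\cI=\nu\hat F_1-\xi\hat F_2+\hat F_3=:f^- .
\]
Hence
\[
\cI(X)=-\int_X^\infty e^{i\xi(Y-X)}f^-(Y)\,dY,\qquad\cO(X)=e^{i\xi X}S\,\cI(0)+\int_0^Xe^{i\xi(X-Y)}f^+(Y)\,dY .
\]
We have $\hat h=(\cO-\cI)/2\xi$ and $\hat u=(\cO+\cI)/2\nu$. The functions $1/\sigma$, $(\nu/\sigma)^{\pm1}$ and $(\xi/\sigma)^{\pm1}$ are tame, and so is $S$ by \eqref{Delta}. This bounds $h$ and $u$. Integrating the equations for $Dv$, $D\Phi$ and $D(h+\Phi_X)$, we obtain
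\[
|w(t)|\leq T^C\sup_{s\leq t}e^{(t-s)/2T}|F(s)| ,
\]
and this argument applies to any bounded source on $X\geq0$. We use it for the difference between $(h,v,\Phi)$ and the solution with $\eta=0$ and the same $F$. This difference solves the sheet problem with a source bounded by $C\int_0^t(1+t-s)|F(s)|\,ds$, which gives the first estimate.

\emph{Step 3: the shock.} By \eqref{green}, $L^\pm(X')=e^{iX'\sinh(\beta\pm\alpha)}L^\pm(0)$ for $X'\leq0$. Boundedness forces $L^+=0$. Since $\hat h$ is proportional to $L^+-L^-$, formula \eqref{Lpm} gives
\[
\hat h(X')=-e^{i|X'|\sinh(\alpha-\beta)}\,\frac{\mu\hat g_1-M\hat g_2-M\hat g_3/\mu}{Z^+}.
\]
The three multipliers in the fraction are tame by \eqref{uniform}. As $\sinh(\alpha-\beta)=\mu/(1+M)-e^{-\alpha}\cosh\beta$, the exponential is estimated as in Step 1. Lemma \ref{recover} concludes.
\end{proof}

Fix $q>1$ such that $q^2<1+M_\pm$. Between the times $t/q^2$ and $t$, no signal can travel from a shock to the sheet, which leads to the following bound.

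\begin{lemma}\label{step}
For $|\eta|\leq1$ and $F=0$, the solution of the full problem satisfies
\[
|w(t)|\leq T^C\sup_{s\leq t}e^{(t-s)/2T}|g(s)|+T^C\sup_{s\leq t/q}e^{(t-s)/2T}|w(s)| .
\]
\end{lemma}

\begin{proof}
Fix $t$. Multiply $(h,v,\Phi)$ by $\psi(s/t)$, where $s$ is the time variable and $\psi$ is smooth, equal to $0$ below $q^{-2}$ and to $1$ above $q^{-1}$. Note that $|\Phi(s)|\leq Cs|w|_s$. The product therefore solves the full problem with data $\tilde F$ and $\tilde g$, where $\tilde F$ and $\tilde g-\psi g$ are supported in $[t/q^2,t/q]$ and bounded by $C|w|_s/t$ and $C|w|_s$.

Let $w^0$ solve the sheet problem with source $\tilde F$. On each side, let $w^1$ solve the shock problem with data $\tilde g-\cB w^0$. By Lemma \ref{single}, the latter solution vanishes on $X=0$ up to time $t$. By uniqueness, $w^0+w^1$ is the truncated solution up to time $t$, and Lemma \ref{single} gives the estimate.
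\end{proof}

\subsection{Functional framework}

For $t\in\CC$, we let $|f(t)|$ denote the supremum of $|f(t,zt)|$ over $0\leq z\leq M$ and both sides.

\begin{definition}
For integers $P,j\geq1$, set $W_{P,j}(t)=|t/T|^P\exp\big(j|\Re t|/T+j\Omega|\Im t|\big)$ and
\[
\|f\|_{P,j}=\sup_{t\in\CC^*}\frac{|f(t)|}{W_{P,j}(t)},\qquad\|F\|'_{P,j}=\sup_{t\in\CC^*}\frac{|F(t)|}{(P/|t|+j/T)\,W_{P,j}(t)} .
\]
We denote by $\cN(P)\in[0,\infty]$ the supremum of $\|w\|_{P',1}$, over all $P'\geq P$ and all solutions of the full problem with $|\eta|\leq1$, $F=0$ and $g$ entire with $\|g\|_{P',1}\leq1$.
\end{definition}

The quantity $\cN(P)$ depends on $T$ and is nonincreasing in $P$. The norms satisfy
\begin{equation}\label{algebra}
\|f\tilde f\|_{P+P',j+j'}\leq\|f\|_{P,j}\|\tilde f\|_{P',j'},\qquad\|fF\|'_{P+P',j+j'}\leq\|f\|_{P,j}\|F\|'_{P',j'} .
\end{equation}

\begin{proposition}\label{upper}
Let $P^\sharp=\lceil C_1\log T\rceil$, where $C_1$ is any sufficiently large constant. For $T$ large, the solutions of the full problem with entire data of finite norm have the following properties.
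\begin{enumerate}[label=\roman*)]
\item $\cN(P^\sharp)\leq T^C$.
\item If $F=0$ and $|\eta|\leq1$, then
\[
\|w\|_{P,1}\leq T^C\Big(\|g\|_{P,1}+\sup_{t\in[-T^2,T^2]\setminus\{0\}}\frac{|h(t)|}{W_{P,1}(t)}\Big)<\infty .
\]
\item If $|\eta|\leq j$, then $\|w\|_{P,j}\leq T^C(1+\cN(P))\big(\|F\|'_{P,j}+\|g\|_{P,j}\big)$.
\item If $|\eta|\leq j$, then $\|(\partial_tw,\eta w)\|'_{P,j}\leq CT\|w\|_{P,j}+C\|F\|'_{P,j}$.
\end{enumerate}
The constants do not depend on $P$, $j$ or $\eta$.
\end{proposition}

\begin{proof}
The dilation $\zeta=1/j$ reduces everything to $j=1$, since it multiplies all the norms by the same factor. We write $W=W_{P,1}$ and drop the indices of the norms. By Lemma \ref{crude} applied on every ray of the $t$-plane, $t^{-P}w(t,zt)$ is entire of exponential type, and $|w|\leq C(\|F\|'+\|g\|)W$ on the imaginary axis. By the Phragm\'en--Lindel\"of principle in the four quadrants, it remains to estimate $|w|/W$ on the real axis, and using $\zeta=-1$ we may take $t>0$. The same reduction applies to the sheet problem.

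For $F=0$, the quantity $y(t)=\sup_{0<s\leq t}|w(s)|/W(s)$ is finite, and Lemma \ref{step} gives
\[
\frac{|w(t)|}{W(t)}\leq T^C\|g\|+T^Cq^{-P}e^{-(1-1/q)t/2T}\,y(t).
\]
If $P\geq P^\sharp$, the coefficient of $y(t)$ is at most $1/2$ for all $t$, which proves i). For any $P$ it is at most $1/2$ when $t\geq T^2$. Hence $y(t)\leq y(T^2)+2T^C\|g\|$ for all $t$, and ii) follows from Lemma \ref{recover}.

For iii), let $w^0$ solve the sheet problem with source $F$. For $s>0$ we have $|F|\leq\|F\|'W'$ and $e^{-s/2T}W'\leq2(e^{-s/2T}W)'$. Lemma \ref{single} thus gives $\|w^0\|\leq T^C\|F\|'$. The difference $w-w^0$ solves the full problem with zero source and the entire boundary data $g-\cB w^0$, so the definition of $\cN$ applies.

For iv), let $\dot w=(\partial_t+z\partial_X)w$ be the derivative along the ray $X=zt$. Cauchy's estimate on the disc of radius $(P/|t|+\Omega)^{-1}$, on which $W\leq CW(t)$, gives $\|\dot w\|'\leq CT\|w\|$. Also $\|\eta w\|'\leq T\|w\|$. By \eqref{lin}, the quantities
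\[
v_t,\qquad\partial_t(i\eta\Phi),\qquad h_t+\Phi_{tX},\qquad\Phi_{tt}+h_X
\]
are bounded by $C(|F|+|\eta w|)$. Hence $h_t-z\Phi_{tt}$ and $\Phi_{tt}-zh_t$ are bounded by $C(|F|+|\eta w|+|\dot w|)$. Since $z\leq M<1$, this controls $\partial_tw$.
\end{proof}

\section{Repeated amplification}\label{s4}

\begin{proposition}\label{lower}
Under Assumption \ref{a3}, let $\Lambda=G_\ba'(\sigma_*)>1$ and $c_*=1/(2\log\Lambda)$. Then
\[
\frac{\log\cN(\lfloor c_*\log T\rfloor)}{\log T}\longrightarrow+\infty\qquad\text{as }T\to\infty .
\]
\end{proposition}

\begin{proof}
Let $\beta_0=\min\beta_\pm$. We fix $C_1$ so large that $C_1\geq c_*$ and $\beta_0C_1\geq3$.

\emph{Step 1: the incident pulse.} Set $\mu_\iota(\sigma)=\nu_\iota+M_\iota\xi_\iota=\cosh(\theta_\iota+\beta_\iota)/\cosh\beta_\iota$. This function is injective on $\overline\HH$, and $\Im\mu_\iota\geq\Im\sigma$. By \eqref{signs}, $\mu_+(\sigma_*)<0$ and $\mu_*':=\mu_+'(\sigma_*)>0$. Let $\sigma_g=V+\mu_+(\sigma_*)$, so that $|\sigma_g|\leq5V$.

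Choose an entire function $\varphi$ of exponential type at most $1$, with $\int_\R\varphi=1$ and $|\varphi^{(k)}(x)|\leq C_ke^{-\sqrt{|x|}}$ on $\R$. The Fourier transform of a suitable Gevrey bump will do. We take $\eta=1$, $F=0$, no data on the left shock, and $g=(g_1,0,0)$ on the right one, with
\[
g_1(t)=(t/T)^{P^\sharp}\,\varphi\Big(\frac{t-T}{\sqrt T}\Big)\,e^{-i\sigma_gt}.
\]
For $0\leq P'\leq P^\sharp$, we have $|1+x/\sqrt T|^{P'}\leq\exp(P^\sharp T^{-1/4}\sqrt{|x|})$. So, for $T$ large, the $k$-th derivative of $(1+x/\sqrt T)^{P'}\varphi(x)$ is bounded on $\R$ by $C_ke^{-\sqrt{|x|}/2}$. In particular, for $P\leq P^\sharp$, the function $(t/T)^{-P}g_1$ is bounded on $\R$ and of exponential type at most $\Omega$. Thus $\|g\|_{P,1}\leq C$, and
\begin{equation}\label{wbound}
|w(t)|\leq C\cN(P)\,(t/T)^Pe^{t/T}\qquad\text{for }t\geq0,\quad 1\leq P\leq P^\sharp .
\end{equation}
For $\Im\zeta\geq0$, integration by parts and dominated convergence give respectively, as $T\to\infty$,
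\begin{align}
\hat g_1(\sigma_g+\zeta)&=O(T^{-N})\ \text{ for all }N,&&\text{if $|\zeta|$ is bounded below},\label{far}\\
\hat g_1(\sigma_g+\zeta)&=\sqrt T\,e^{i\zeta T}(1+o(1)),&&\text{if }\zeta=O(T^{-1}\log T).\label{near}
\end{align}

\emph{Step 2: the functional equation.} By \eqref{wbound} with $P=P^\sharp$, Laplace transforms exist for $\Im\sigma>1/T$. Take $\alpha=\theta_\iota+\beta_\iota$, and integrate \eqref{green} over the wedge, with $\theta=\beta_\iota\mp\alpha$. The frequency of $e_\theta$ is $\sigma$ or $G_\iota(\sigma)$ on the sheet, and $V_\iota+\mu_\iota(\sigma)$ on the shock. Hence $|e_\theta|\leq e^{-t\Im\sigma}$ in the wedge, and the integrals converge. We obtain
\[
\cI_\iota(\sigma)=L^-,\qquad\cO_\iota(G_\iota(\sigma))=L^+,
\]
where $\cI,\cO$ are taken on the sheet and $L^\pm$ on the shock. Eliminating $\hat h$ in \eqref{Lpm}, we get
\begin{equation}\label{functional}
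\cI_\iota(\sigma)=\varrho_\iota(\sigma)\,(S\cI)_\iota(G_\iota(\sigma))+s_\iota(\sigma),\qquad\varrho_\iota=\frac{\sinh^2\theta_\iota+\kappa_\iota}{\sinh^2(\theta_\iota+2\beta_\iota)+\kappa_\iota},
\end{equation}
with $s_-=0$ and $s_+=(1-\varrho_+)\,\mu_+\,\hat g_1(V+\mu_+)$. By \eqref{uniform}, $\varrho_\iota$ is continuous on $\overline\HH$, and $0<\varrho_\iota<1$ on $\cJ$.

For a word $\bb=(\iota_0,\dots,\iota_{k-1})$, possibly empty, and a further sign $\iota_k$, define along the orbit of $\sigma$
\[
m_{\bb,\iota_k}(\sigma)=-\frac{\nu_{-\iota_0}^2}{\Delta}(\sigma_0)\prod_{i=0}^{k-1}\varrho_{\iota_i}(\sigma_i)\,S_{\iota_i\iota_{i+1}}(\sigma_{i+1}).
\]
By \eqref{scatter} and $K$ iterations of \eqref{functional}, the trace of $h$ on the sheet satisfies
\begin{equation}\label{sum}
\hat h(\sigma)=\sum_{|\bb|<K}m_{\bb,+}(\sigma)\,s_+(G_\bb(\sigma))+\sum_{|\bb|=K}\sum_\iota m_{\bb,\iota}(\sigma)\,\cI_\iota(G_\bb(\sigma)).
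\end{equation}

\emph{Step 3: size of the terms.} Fix $B\in(0,1)$ and $K$. We evaluate \eqref{sum} at $\sigma=\sigma_*+i\gamma$, with $\gamma=BT^{-1}\log T$, and let $T\to\infty$. By \eqref{Delta}, $m_{\bb,\iota}=O(T^{5|\bb|+5})$. Moreover, if $P=(c'+o(1))\log T$ and $c',B'>0$ are fixed, then
\begin{equation}\label{gamma}
\int_0^\infty(t/T)^Pe^{t/T-B'tT^{-1}\log T}\,dt=\frac{T\,P!}{(B'\log T-1)^{P+1}}\leq T^{1+c'\log(c'/B')+o(1)} .
\end{equation}
In the last sum of \eqref{sum}, $\Im G_\bb(\sigma)\geq e^{2\beta_0K}\gamma$. By \eqref{wbound} with $P=P^\sharp$, Proposition \ref{upper} i) and \eqref{gamma}, this sum is bounded by
\begin{equation}\label{rem}
T^{5K+C+C_1\log(C_1/B)-2\beta_0C_1K+o(1)}\leq T^{C+C_1\log(C_1/B)-K+o(1)} .
\end{equation}

In the first sum, if $\bb$ is not a power of $\ba$, then $G_\bb(\sigma)$ tends to $G_\bb(\sigma_*)\neq\sigma_*$. By the injectivity of $\mu_+$ and \eqref{far}, the term is $O(T^{-N})$ for all $N$.

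Let now $\bb=\ba^k$, with $k\geq0$. The orbit of $\sigma_*$ lies in $\cJ$, where $\nu_\iota$, $\varrho_\iota$ and the entries of $\Delta S$ do not vanish. So $m_{\bb,+}$ has a pole of order exactly $rk+r_0$ at $\sigma_*$. Here $r_0\geq1$ is the order of $\Delta$ at $\sigma_*$, and $r\geq1$ is the sum of its orders over one period of the orbit. Also $G_\bb(\sigma)=\sigma_*+i\Lambda^k\gamma+O(\gamma^2)$. By \eqref{near}, the modulus of this term is $T^{\epsilon_k+o(1)}$, where
\[
\epsilon_k=rk+r_0+\tfrac12-B\mu_*'\Lambda^k .
\]

\emph{Step 4: conclusion.} For $B$ outside a countable set, the $\epsilon_k$ are pairwise distinct. They tend to $-\infty$, so they have a maximum $\epsilon(B)$. Choose $K$ so large that the corresponding word is shorter than $K$, and that the exponent in \eqref{rem} is less than $\epsilon(B)-1$. Then $|\hat h(\sigma)|=T^{\epsilon(B)+o(1)}$. We compare this with the upper bound given by \eqref{wbound} and \eqref{gamma} for $P=\lfloor c_*\log T\rfloor$, and get
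\[
\liminf_{T\to\infty}\frac{\log\cN(\lfloor c_*\log T\rfloor)}{\log T}\geq\epsilon(B)-1-c_*\log(c_*/B).
\]
Taking $k=\lfloor2c_*\log(1/B)\rfloor$, for which $B\Lambda^k\leq1$, shows that $\epsilon(B)\geq2c_*\log(1/B)-C$. The right-hand side above therefore tends to $+\infty$ as $B\to0$.
\end{proof}

\section{Nonlinear instability}\label{s5}

This section proves Theorem \ref{th loop}. Until the last paragraph, Assumption \ref{a3} holds and $n$ is a large integer. The constants do not depend on $n$.

\subsection{Choice of the leading term}

Let $A(P)=T^{C_2}(1+\cN(P))$, where $C_2\geq3$ is so large that $T^{C_2}$ dominates the factors $T^C$ and $CT$ of Proposition \ref{upper}, their products, and twice these. Set $P_i=2^i\lfloor c_*\log T\rfloor$. There is $i_0$, independent of $T$, such that $P_{i_0}\geq P^\sharp$, and so $A(P_{i_0})\leq T^C$.

If $A(P_i)<A(P_{i+1})^{n+3}$ held for all $i<i_0$, then $A(P_0)$ would be bounded by a power of $T$ depending only on $n$. This contradicts Proposition \ref{lower} for $T$ large. We fix such a $T\geq n$, and the largest $i<i_0$ for which the inequality fails. Then
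\[
A:=A(2P_i)<\infty,\qquad\cN(P_i)>A^{n+1}.
\]
By Proposition \ref{upper} ii), there are $P\geq P_i$, $|\eta|\leq1$ and an entire solution $w$ of the full problem, with $F=0$, such that
\begin{equation}\label{leading}
\|w\|_{P,1}=1,\qquad\|g\|_{P,1}\leq A^{-n}.
\end{equation}
The point of this choice is that $w$ is amplified by $A^n$, while the higher order terms will be amplified by at most $A$.

Write $W=W_{P,1}$. We have $P<P^\sharp$ by Proposition \ref{upper} i). We also have $|\eta|\geq1/(\Omega T)$, for otherwise Lemma \ref{crude} would apply on both axes and give $\|w\|_{P,1}\leq C\|g\|_{P,1}$. By Proposition \ref{upper} ii), and after the dilation $\zeta=-1$ if necessary, one of the wedges contains a point $(t_*,X_*)$ such that
\begin{equation}\label{tstar}
0<t_*\leq T^2,\qquad|h(t_*,X_*)|\geq A^{-1}W(t_*).
\end{equation}
Lemma \ref{crude} gives $|w(t_*)|\leq Ce^{\Omega t_*}A^{-n}W(t_*)$. Hence $t_*\geq P^\sharp\geq P$ when $n$ is large. It follows that $W(t)\leq CW(t_*)$ on
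\[
\mathcal{U}=\big\{(t,y)\in\CC^2:\ \operatorname{dist}(t,[0,t_*])<2,\ |\Im y|<1\big\}.
\]

\subsection{An analytic solution between the shocks}

Let $\bw_1=2\Re(we^{i\eta y})$ and $\mathbf{g}=2\Re(ge^{i\eta y})$, extended holomorphically. We look for a solution $\bw=\sum_{j\geq1}\eps^j\bw_j$ of \eqref{nl int}, \eqref{sheet}, \eqref{nl shock}, with outer trace
\begin{equation}\label{trace}
U^o=\bar U^o+\eps\,\mathcal{C}\mathbf{g}.
\end{equation}
For $j\geq2$, the term $\bw_j$ solves the linearized problem whose data are the coefficients of $\eps^j$ in the nonlinear terms. These involve only $\bw_1,\dots,\bw_{j-1}$. By induction and Lemma \ref{crude}, $\bw_j$ is real, and is a trigonometric polynomial with frequencies $k\eta$, $|k|\leq j$, and entire coefficients.

We extend the norms to such polynomials by summing over the modes, which preserves \eqref{algebra}, and set
\[
m_j=\|\bw_j\|_{jP,j}+\|(\partial_t\bw_j,\partial_y\bw_j)\|'_{jP,j},\qquad m(\tau)=\sum_{j\geq1}m_j\tau^j .
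\]
By Proposition \ref{upper} iv), $m_1\leq A$. For $j\geq2$ we have $jP\geq2P_i$. So points iii) and iv) of that proposition, together with \eqref{algebra}, show that $m_j$ is at most the coefficient of $\tau^j$ in $CA\,m^2/(1-Cm)$. Since $A$ is large, an induction on the partial sums gives
\begin{equation}\label{majorant}
m(\tau)\leq2A\tau,\qquad\sum_{j\geq2}m_j\tau^j\leq CA^3\tau^2,\qquad\text{for }0\leq\tau\leq A^{-3}.
\end{equation}
Now $|\bw_j(t,zt,y)|\leq m_j\big(W(t)e^{|\Im y|}\big)^j$ for $0\leq z\leq M$. We take $\eps=A^{-5}/W(t_*)$. The series then converges for $(t,y)\in\mathcal{U}$ and $X=zt$, where
\begin{equation}\label{sizes}
|\bw|\leq CA^{-4},\qquad|\bw-\eps\bw_1|\leq CA^{-7},\qquad|\eps\mathbf{g}|\leq CA^{-n}.
\end{equation}

Let us check that the sum is analytic in $X$ as well, up to the boundary. By Cauchy's formula on large circles and \eqref{bernstein}, on every bounded set of $\CC^2$ and for $|\Im y|<1$, we have $|\bw_j|\leq m_jK^j$, with some $K$ independent of $j$. As $\bw_j$ vanishes to order at least $j$ at the origin of $\CC^2$, the Schwarz lemma gives convergence near that point. Next, for $(t,y)\in\mathcal{U}$, the function $z\mapsto\bw_j(t,zt,y)$ is bounded by $m_jK^j$ on the disc $|z|\leq2$, and by $m_j(CW(t_*))^j$ on $[0,M]$. By the two-constants theorem, it is bounded by $m_j(2CW(t_*))^j$ on a complex neighborhood of $[0,M]$ independent of $j$, and \eqref{majorant} applies again.

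Thus $\bw$ is real analytic near the closed wedges truncated at $t=t_*$. It solves \eqref{nl int}, \eqref{sheet} and \eqref{nl shock} there. By \eqref{sizes}, $X\mapsto X+\Phi$ is a diffeomorphism, and we have obtained a solution of \eqref{euler} between the shocks, with a vortex sheet.

\subsection{Recovering the initial data}

Ahead of a shock, all characteristics run into it. We can therefore solve the equations in the direction normal to the shock, starting from \eqref{trace}.

Let $\psi(t)$ be equal to $1$ on $[0,t_*]$ and supported in $[-1,t_*+1]$, with derivatives bounded independently of $n$. Set $\tilde\chi=Mt+\psi(t)\Phi(t,Mt,y)$, where $\Phi$ now belongs to the nonlinear solution. By \eqref{sizes}, the bound $t_*\leq A$ and Cauchy's estimates, $\tilde\chi-Mt$ is bounded by $C_kA^{-3}$ in $C^k$, and $\eps\psi\mathbf{g}$ by $C_kA^{-n}$. Write \eqref{euler} in symmetric form $\mathsf{A}_0U_t+\mathsf{A}_1U_x+\mathsf{A}_2U_y=0$, with $\mathsf{A}_0>0$. In the variable $x'=x-\tilde\chi$, we solve
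\begin{equation}\label{outer}
(\tilde\chi_t\mathsf{A}_0-\mathsf{A}_1+\tilde\chi_y\mathsf{A}_2)\,U_{x'}=\mathsf{A}_0U_t+\mathsf{A}_2U_y,\qquad U|_{x'=0}=\bar U^o+\eps\psi\,\mathcal{C}\mathbf{g},
\end{equation}
for $t\in\R$ and $y$ modulo $2\pi/|\eta|$. By the Lax inequalities the matrix on the left is positive definite. So \eqref{outer} is a symmetric hyperbolic Cauchy problem with evolution variable $x'$, and the constant $\bar U^o$ satisfies the equation.

As long as $U-\bar U^o$ is small in $C^1$, the classical energy estimate \cite[Chapter 2]{Majda84} gives, for a norm $\|\cdot\|_k$ equivalent to that of $H^k_{t,y}$,
\[
\frac{d}{dx'}\|U-\bar U^o\|_k\leq C_k\big(A^{-3}+\|U-\bar U^o\|_{C^1}\big)\|U-\bar U^o\|_k .
\]
The Sobolev constants are uniform, since the period is at least $2\pi$. The support of the initial perturbation has area at most $CT^3$, so its norm is at most $C_kA^{1-n}$. By a continuity argument with $k=3$, the solution exists for $0\leq x'\leq A$. It is smooth, and $\|U-\bar U^o\|_{C^k}\leq C_kA^{1-n}$ for all $k$.

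Finally, since $\mathsf{A}_0>0$, the planes $t+cx'=\mathrm{const}$ are spacelike for \eqref{outer} when $c$ is small. Hence $U=\bar U^o$ for $t+cx'\geq t_*+1$. For $t\geq0$ the solution is thus constant on $x'\geq Ct_*$, and we extend it by this constant.

Doing this on both sides, we obtain a piecewise smooth solution $U$ on $[0,t_*]$, of period $2\pi/|\eta|$ in $y$. The Rankine--Hugoniot conditions hold by \eqref{nl shock} and \eqref{trace}, and the Lax inequalities hold by \eqref{sizes}.

\subsection{End of the proof of Theorem \ref{th loop}}

Since $1/|\eta|\leq\Omega T\leq A$, there is $\lambda\in[A^{\sqrt n},2A^{\sqrt n}]$ such that $\lambda|\eta|$ is an integer. Set
\[
U^n(t,x,y)=U(\lambda t,\lambda x,\lambda y),\qquad t_n=t_*/\lambda\leq A^{1-\sqrt n}.
\]
This solution is $2\pi$-periodic in $y$, and $A\geq n$. Its initial perturbation is supported in $|x|\leq Ct_n$, and has $C^k$ norm at most $C_kA^{k\sqrt n+1-n}$ on each side. This proves point i) of Definition \ref{def unstable}. Point ii) follows from \eqref{sizes} and the bound on the outer solution.

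For the linear solution \eqref{leading}, the equation $h_X=-Du$ and the bounds $m_1\leq A$, $P\leq t_*$ give $|h_X(t_*)|\leq CAW(t_*)$. By \eqref{tstar}, $|h(t_*,X)|\geq W(t_*)/2A$ for $X$ in an interval of length $cA^{-2}$. By \eqref{sizes}, on each corresponding curve $X=\mathrm{const}$, the density $\rho(t_*)$ has oscillation at least $cA^{-6}$ over one period, whose length is at most $CA$. After rescaling,
\[
\|\rho^n(t_n)\|_{C^{0,s}(\mathcal{D}_n)}\geq cA^{-7}\lambda^s,\qquad\|\nabla\rho^n(t_n)\|^2_{L^2(\mathcal{D}_n)}\geq cA^{-15}\lambda|\eta| .
\]
For the second bound we used that the Dirichlet integral over one period is invariant under dilations, and that there are $\lambda|\eta|$ periods. Both bounds tend to infinity, so $\bar U$ is unstable under Assumption \ref{a3}.

Suppose now that the parameters of $\bar U$ are the limit of those of planar solutions $\bar U_\ell$ satisfying Assumption \ref{a3}. For each $\ell$, pick one of the solutions just constructed near $\bar U_\ell$, with the following properties. Its final time, the $C^\ell$ norm and the width of the support of its initial perturbation, and the distances in point ii) are at most $1/\ell$. Both norms in point iii), with $s=1/\ell$, are at least $\ell$. On $1/2\leq|x|\leq1$, join the constant states of $\bar U_\ell$ to those of $\bar U$ with a fixed cutoff, and solve this smooth Cauchy problem for a short time. By finite speed of propagation the solution near the fronts is unchanged for $\ell$ large. The resulting sequence shows that $\bar U$ is unstable.\qed

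\begin{remark}
The rescaled linear solutions $\eps\bw_1$ satisfy the same lower bounds, while their data $\eps\mathbf{g}$ tend to zero in $C^\infty$ and vanish at $t=0$ to an order tending to infinity. Under Assumption \ref{a3}, the linearized problem therefore has no estimate with a finite loss of derivatives.
\end{remark}

\section{The cases of weak and strong shocks}\label{s6}

It remains to find parameters satisfying Assumption \ref{a3}. We begin by locating the orbits which return.

\begin{lemma}\label{confine}
If $G_\bb(\sigma_*)=\sigma_*\in\cJ$, then the orbit of $\sigma_*$ lies in $\overline\cJ$.
\end{lemma}

\begin{proof}
It suffices to see that $G_\pm$ preserve $\overline\HH\setminus\overline\cJ$. They preserve $\HH$. If $\sigma<1-V$, then $\nu_+<-1$ and $G_+(\sigma)<\sigma$. Likewise $G_-(\sigma)<\sigma$ if $\nu_-\leq-1$, and $G_-(\sigma)\in\HH$ if $|\nu_-|<1$. The case $\sigma>V-1$ is symmetric.
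\end{proof}

\subsection{Weak shocks}

\begin{proof}[Proof of Theorem \ref{th weak}]
The hypothesis reads $e^{-2\beta_+}+e^{-2\beta_-}<1$. If $\sigma$, $G_+(\sigma)$ and $G_-(\sigma)$ all lie in $\overline\cJ$, then $\vartheta_\pm\leq\Theta-2\beta_\pm$, so
\[
2V=\cosh\vartheta_++\cosh\vartheta_-\leq\cosh(\Theta-2\beta_+)+\cosh(\Theta-2\beta_-).
\]
As $V\to\infty$, the right-hand side is equivalent to $2V(e^{-2\beta_+}+e^{-2\beta_-})$. So this is impossible for $V\geq V_1$, with $V_1$ large. By Lemma \ref{confine}, the letters of a returning word are then determined one after the other, and every returning word is a power of the shortest one.

Take $\sigma_*=\sigma^\flat$, and evaluate $\vartheta_\pm$ at this point. They are continuous in $V$, with $\vartheta_+\to0$ and $\cosh\vartheta_-\sim2V$ as $V\to\infty$. We increase $V_1$ so that $\vartheta_->2\beta_-$ for $V\geq V_1$. The function
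\[
V\longmapsto\cosh(\vartheta_++2k\beta_+)+\cosh(\vartheta_--2\beta_-)-2V
\]
is positive at $V_1$ if the integer $k$ is large, and tends to $-\infty$. It therefore vanishes at some $V>V_1$. For this value,
\[
G_+^k(\sigma^\flat)=-V+\cosh(\vartheta_--2\beta_-)\in\cJ,\qquad G_-\big(G_+^k(\sigma^\flat)\big)=\sigma^\flat .
\]
Assumption \ref{a3} holds and Theorem \ref{th loop} applies. Since $V_1$ can be taken arbitrarily large, the proof is complete.
\end{proof}

\subsection{Strong shocks}

For strong shocks many words compete, and we must show that their returns generically occur for different parameters. Since $M^2\leq1/R$, Theorem \ref{th strong} follows from Theorem \ref{th loop} and the next result.

\begin{proposition}
There is an absolute constant $\beta^*>0$ such that the parameters satisfying Assumption \ref{a3}, with $\sigma_*=0$, are dense in $\{V>\sqrt2,\ 0<\beta_\pm<\beta^*\}$.
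\end{proposition}

\begin{proof}
\emph{Step 1: two flows.} Set $s=\sigma/(V-1)$, $\delta=2/(V-1)$ and $c_\delta(e)=\sqrt{e^2+\delta e}$. Then $\delta<\delta_0:=2/(\sqrt2-1)<5$, and $\sinh\vartheta_\pm=(V-1)\,c_\delta(1\mp s)$. Let $f_\pm^\tau$ be the flows of $\dot s=\pm c_\delta(1\mp s)$ on $(-1,1)$. They decrease $\vartheta_\pm$ at unit rate, so $G_\pm=f_\pm^{-2\beta_\pm}$ as long as the trajectory stays in this interval. We also allow $\delta=0$. For $0<e\leq2$,
\[
e\leq c_\delta(e)\leq\min(3\sqrt e,4),\qquad c_\delta'(e)\geq1 .
\]
Let $L=2000$, and fix $e_0,\tau_0>0$ such that $3L\sqrt{2e_0}\leq1$ and $8(1+L)\tau_0\leq e_0$. Set $\beta^*=\tau_0/32$ and $\mathcal{K}=[-1+e_0,1-e_0]$. Consider a block
\[
\mathcal{T}=f_+^{\tau_+}\circ f_-^{\tau_-},\qquad0<\tau_+<\tau_0,\quad1/L\leq\tau_-/\tau_+\leq L .
\]
Its trajectories starting in $\mathcal{K}$ travel at most $e_0/2$. At the right end of $\mathcal{K}$ the displacement is at most $\tau_+/L-\tau_-\leq0$, and at the left end it is at least $\tau_+-\tau_-/L\geq0$. So $\mathcal{T}$ maps $\mathcal{K}$ into itself, and $0<\mathcal{T}'\leq e^{-\tau_+}$. On $|s|\leq1/2$ the speeds lie in $[1/2,4]$. Therefore
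\begin{equation}\label{blocksign}
\mathcal{T}(0)>0\ \text{ if }\tau_-/\tau_+<1/8,\qquad\mathcal{T}(0)<0\ \text{ if }\tau_-/\tau_+>8 .
\end{equation}

\emph{Step 2: returning words.} Fix parameters $(\bar\delta,\bar\beta_+,\bar\beta_-)$ in the region under consideration. By symmetry we may assume $\bar\beta_-\leq\bar\beta_+$. Starting from $s=0$, apply $G_+$ sixteen times, then apply $G_-$ until $s\geq0$, and repeat. Let $l_i$ be the length of the $i$-th run of $G_-$. By the bounds on the speeds, each run of $G_-$ ends in $[0,8\bar\beta_-]$, and each run of $G_+$ ends in $[-128\bar\beta_+,-8\bar\beta_+]$. Hence $2\bar\beta_+\leq2l_i\bar\beta_-\leq258\bar\beta_+$. With $l=\min_il_i$, we get $l\leq l_i\leq129\,l$.

Let $\ba_N$ be the word formed by the first $N$ pairs of runs. We now let the parameters vary in the set
\[
0\leq\delta<\delta_0,\qquad0<\beta_+<\beta^*,\qquad\frac1L\leq\frac{l\beta_-}{16\beta_+}\leq9 ,
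\]
which contains the fixed ones. There the blocks $\mathcal{T}_i=f_+^{32\beta_+}\circ f_-^{2l_i\beta_-}$ satisfy the conditions of Step 1, so
\[
H_N=\mathcal{T}_1\circ\dots\circ\mathcal{T}_N(0)
\]
is analytic. Where $H_N=0$, we have $G_{\ba_N}(0)=0$, with an orbit in $\cJ$.

We have $\partial_{\beta_+}H_N>0$ and $\partial_{\beta_-}H_N\leq-c$, with $c$ independent of $N$. Indeed all blocks contribute with the same sign, and the contribution of $\mathcal{T}_1$ is bounded away from zero. By \eqref{blocksign} and $129/L<1/8$, the function $H_N$ is positive at the lower end of the range of $\beta_-$ and negative at the upper end. Its zero set is therefore an analytic graph
\[
\beta_-=\Psi_N(\delta,\beta_+),\qquad(\delta,\beta_+)\in[0,\delta_0)\times(0,\beta^*),
\]
where $\Psi_N$ is strictly increasing in $\beta_+$ and tends to $0$ with $\beta_+$. At the fixed parameters, the composition $\mathcal{T}_1\circ\dots\circ\mathcal{T}_N$ sends some point of $\mathcal{K}$ to $0$, so $|H_N|\leq e^{-32N\bar\beta_+}$. Hence $\Psi_N(\bar\delta,\bar\beta_+)\to\bar\beta_-$.

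It thus suffices to fix $N$ and to prove Assumption \ref{a3} almost everywhere on the part $\Sigma$ of this graph where $\delta>0$.

\emph{Step 3: the other words.} Split a nonempty word $\bb$ into maximal runs. To a run of $k$ letters $\pm$, associate the map $\sigma\mapsto\pm\big(V-\cosh(\vartheta_\pm(\sigma)-2k\beta_\pm)\big)$. Let $H_\bb$ be the image of $0$ under these maps, applied from the last run to the first. It is well defined and analytic on the open set $\mathcal{R}_\bb$ of parameters for which $2k\beta_\pm<\Theta$ for every run. Indeed, a run which starts with $\vartheta_\pm\in(0,\Theta]$ then ends with $\vartheta_\pm<\Theta$, that is, with $\vartheta_\mp\in(0,\Theta]$.

We remove from $\Sigma$ the null set where $\Theta$ is an integer multiple of $2\beta_+$ or of $2\beta_-$. At the remaining points, by Lemma \ref{confine}, the equality $G_\bb(0)=0$ implies that the parameters lie in $\mathcal{R}_\bb$ and that $H_\bb=0$.

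Suppose that this happens on a subset of $\Sigma$ of positive measure. For each $\delta\in(0,\delta_0)$, the set of $\beta_+$ corresponding to $\Sigma\cap\mathcal{R}_\bb$ is a nonempty interval with left end $0$. So $\Sigma\cap\mathcal{R}_\bb$ is connected, and $H_\bb$ vanishes identically on it. We now fix any $\beta_+<\beta^*$ and let $\delta\to0$. As $\Theta\to\infty$, the point of $\Sigma$ eventually lies in $\mathcal{R}_\bb$. In the variable $s$, the maps associated with single letters tend to
\[
\phi_\pm(s)=\pm\big(1-x_\pm(1\mp s)\big),\qquad x_\pm=e^{-2\beta_\pm}.
\]
Thus the polynomial $\mathcal{P}_\bb(x_+,x_-)=\phi_{\iota_0}\circ\dots\circ\phi_{\iota_{k-1}}(0)$, where $\bb=(\iota_0,\dots,\iota_{k-1})$, vanishes on an arc of the curve $\mathcal{P}_{\ba_N}=0$.

On $(0,1)^2$, the two partial derivatives of $\mathcal{P}_{\ba_N}$ are nonzero and of opposite signs. The arc can therefore be continued analytically, with both coordinates decreasing, until one of them tends to $0$. It reaches the region $x_++x_-<1$, and $\mathcal{P}_\bb$ still vanishes along it. In that region the injective maps $\phi_\pm$ send $[-1,1]$ onto disjoint subintervals. Two words of the same length whose compositions fix $0$ must then coincide. So $\bb^{|\ba_N|}=\ba_N^{|\bb|}$, and $\bb$ is a power of the shortest word $\mathbf{r}$ of which $\ba_N$ is a power.

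There are countably many words. Consequently, at almost every point of $\Sigma$, all returning words are powers of $\mathbf{r}$. Their exponents are the multiples of the period $k_0$ of $0$ under $G_{\mathbf{r}}$. The orbit of $0$ along $\mathbf{r}^{k_0}$ is part of its orbit along $\ba_N$, hence lies in $\cJ$. Assumption \ref{a3} holds with $\ba=\mathbf{r}^{k_0}$.
\end{proof}

\end{document}
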